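\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{sectsty}
\allsectionsfont{\sffamily\mdseries\upshape}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\title{Analytic reparametrizations of translation toral flows with Lebesgue spectrum of prescribed multiplicity}
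\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every even measurable function $m:\R\to\{1,2,\ldots,\infty\}$ is the spectral multiplicity function of a real analytic reparametrization, with Lebesgue maximal spectral type, of a minimal translation flow on $\T^3$. The same holds in all higher dimensions, and there is a similar statement for time-one maps. A general symmetric absolutely continuous spectrum can be prescribed outside a set of arbitrarily small measure. This exceptional set cannot be removed, and no eigenvalue can be added.
\end{abstract}

\section{Introduction}

Kolmogorov raised the problem of the spectrum of analytic flows on tori in his ICM address \cite{Kicm}. Abdedou, Fayad and Kessi \cite{AFK} showed that a real analytic reparametrization of a minimal translation flow on $\T^5$ can have Lebesgue spectrum of infinite multiplicity. Their example leads to the following question: {\it Which unitary groups with Lebesgue maximal spectral type come from analytic reparametrizations of translation flows, and in which dimensions?}

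Two restrictions are known. The multiplicity function must be even, because Koopman operators commute with complex conjugation. The dimension must be at least three, because smooth reparametrizations on $\T^2$ are never mixing \cite{Ka,Koc}. We prove that there is no other restriction.

Let $\T=\R/\Z$. As in \cite[Corollary 1]{AFK}, we reparametrize the translation flow of frequency $\omega\in\R^n$ by $1/\Phi$, where $\Phi>0$. In other words we consider the flow of the vector field $\omega/\Phi$, which preserves the measure $\Phi(z)dz$. Spectral statements refer to functions of zero average.

\begin{theorem}\label{main}
Let $n\geq3$ and let $m:\R\to\{1,2,\ldots,\infty\}$ be even and measurable. There are a minimal translation flow $\omega$ on $\T^n$ and a strictly positive real entire function $\Phi$ such that the flow of $\omega/\Phi$ has Lebesgue maximal spectral type and multiplicity function $m$.

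Such pairs $(\omega,\Phi)$ are dense. In particular, $\Phi$ can be taken as close to $1$ as we wish on any bounded complex domain.
\end{theorem}

The theorem of \cite{AFK} is the case $n=5$, $m\equiv\infty$. On $\T^3$ we obtain Lebesgue spectrum of any finite or infinite multiplicity. We also obtain every nonempty subset of $\{1,2,\ldots,\infty\}$ as the set of spectral multiplicities of an analytic mixing flow (see \cite{D} for the history of the multiplicity problem). By the classical construction recalled in \cite{AFK}, all these flows appear on the invariant torus $\{r=\omega\}$ of the Hamiltonian $(|r|^2-|\omega|^2)/2\Phi(z)$, an analytic perturbation of a convex integrable system with three degrees of freedom.

The proof also gives absolutely continuous types other than Lebesgue, and it can prescribe the spectrum of the time-one map instead of that of the flow.

\begin{theorem}\label{general}
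Let $n\geq 3$. Each of the following holds for a dense set of pairs $(\omega,\Phi)$, with $\omega$ minimal and $\Phi$ strictly positive and real entire.
\begin{enumerate}
\item[(a)] Given an even measurable $m:\R\to\{0,1,\ldots,\infty\}$ and $\eps>0$, the flow has purely absolutely continuous spectrum with multiplicity function $m+\one_Z$, where $Z\subset\{m=0\}$ has measure less than $\eps$.
\item[(b)] Given an even measurable $m:\T\to\{1,2,\ldots,\infty\}$, the time-one map has Lebesgue maximal spectral type and multiplicity function $m$.
\end{enumerate}
\end{theorem}

The spectrum of an aperiodic flow is the whole line, so $Z$ cannot be omitted when $m$ vanishes on an interval. One could still hope to omit it when $\{m>0\}$ meets every interval in positive measure, or to prescribe a singular part as well. Both are impossible. Call a flow $\{T^t\}$ {\it uniformly rigid} if $T^{t_j}\to{\rm Id}$ uniformly for some sequence $t_j\to\infty$. By the Riemann--Lebesgue lemma, such a flow has no absolutely continuous component.

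\begin{theorem}\label{obstruction}
Consider all real analytic reparametrizations of translation flows, in all dimensions, that are not uniformly rigid.
\begin{enumerate}
\item[(a)] None of them has a nonzero eigenvalue.
\item[(b)] There is a symmetric open dense subset of $\R$ that carries the maximal spectral type of none of them. There is also a dense $G_\delta$ subset of $\R$ that is null for all these types.
\end{enumerate}
\end{theorem}

We do not have an exact description of the sets that occur as $\{m>0\}\cup Z$.

Kolmogorov \cite{K53} proved that analytic reparametrizations on $\T^2$ are linearizable when the frequency is Diophantine. For Liouville frequencies they may be weakly mixing \cite{S} or have mixed spectrum \cite{FKW}. Mixing examples on $\T^3$ were found by Fayad \cite{F}, who used frequency vectors introduced by Yoccoz \cite{Y} to make the Birkhoff sums stretch alternately in two directions. In \cite{AFK} three directions stretch at each time. This gives square summable correlations and explains the dimension five. Infinite multiplicity is then derived from the criterion of Fayad, Forni and Kanigowski \cite{FFK}. The cases of $\T^3$ and $\T^4$ are left open there.

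Finite multiplicity requires another mechanism. Prikhod'ko \cite{P} studied simple Lebesgue spectrum for abstract rank one flows. The work closest to ours is the recent preprint of OpenAI \cite{OAI}, which constructs a $C^\infty$ diffeomorphism of $\T^3$ with simple Lebesgue spectrum. The case $m\equiv1$ of Theorem \ref{general}(b) gives such a diffeomorphism that is real analytic and embeds in an analytic flow.

Our general scheme, a relative of the method of Anosov and Katok \cite{AK}, is that of \cite{OAI}. One passes from an integrable twist to a nearby one by a slow transverse drift, computes the new spectral densities by stationary phase, and smooths them by a small variation of the speed. Sinusoidal modulations of the densities improve cyclicity, and the generating vector is renormalized along the way. We use no statement of \cite{OAI}.

Two further ingredients handle time changes and arbitrary multiplicities. The first addresses the fact that a time change can only delay a piece of orbit, and one delay acts on all harmonics at once. We take sums of independent random delays indexed by binary digits, as in a Riesz product, so that each harmonic feels only one digit. This modulates the spectral density by an arbitrary weight, with a strength that does not decrease along the construction.

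The second is that the same delays make the Fourier coefficients along the new orbits nearly Gaussian. If $g$ is orthogonal to the cyclic spaces of $f_1,\ldots,f_J$, the limit law is invariant under a change of sign of the coefficient of $g$. A weight that is odd in this coefficient leaves the whole spectral matrix of the $f_i$ unchanged, and yet it moves a fixed proportion of $g$ into their cyclic spaces.

\section{Notations and definitions}\label{sec.def}

\begin{itemize}
\item We write $e(t)=e^{2\pi it}$, and $|E|$ for the Lebesgue measure of $E$. A {\it band} is a nontrivial compact interval in $(0,\infty)$. Matrices carry the operator norm.

\item {\it Parameters.} Let $\cP$ be the set of pairs $p=(\omega,\Phi)$, where $\omega\in\R^n$ and $\Phi$ is entire, $\Z^n$-periodic and strictly positive on $\R^n$. We use uniform convergence on bounded subsets of $\C^n$. As an open subset of a Fr\'echet space, $\cP$ has a complete metric. Density in Theorems \ref{main} and \ref{general} refers to this space.

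\item {\it Spectral measures.} Let $T_p^t$ be the flow of $\omega/\Phi$ and $\mu_p=\Phi\,dz$. The norms $\|\cdot\|_p$ of $L^2(\mu_p)$ are equivalent norms on $L^2=L^2(\T^n,\C)$, locally uniformly in $p$. Define the self-adjoint operator $A_p$ by $f\circ T^t_p=e(tA_p)f$. For a column $F=(f_1,\ldots,f_J)$ of functions in $L^2$, the matrix spectral measure is
$$\sigma^p_F(E)=\int(\one_E(A_p)F)\,F^*\,d\mu_p .$$
Let $\cC_p(F)$ be the closed span of the functions $f_i\circ T_p^t$, and let $d(p,F,g)$ be the distance from $g$ to $\cC_p(F)$ for $\|\cdot\|_p$.

\item {\it Continuity.} The map $(p,f)\mapsto f\circ T_p^t\in L^2$ is continuous, even for the $C^1$ topology on $\Phi$. This has three consequences.
\begin{enumerate}
\item[(C1)] $\sigma_F^p$ is weakly continuous in $(p,F)$, by L\'evy's theorem. So $\sigma_f^p(E)$ is upper semicontinuous for closed $E$ and lower semicontinuous for open $E$.
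\item[(C2)] $\psi(A_p)f$ is continuous in $(p,f)$ for $\psi\in C_0(\R)$, since $\psi$ is a uniform limit of Fourier transforms of integrable functions.
\item[(C3)] $d$ is upper semicontinuous, as an infimum of continuous functions.
\end{enumerate}

\item {\it Test functions.} A test function is a map $Q:\C^J\to\C$ that is Lipschitz on the unit sphere and satisfies $Q(zv)=|z|^2Q(v)$ for $z\in\C$. Its norm $\|Q\|$ is the sum of its supremum and its Lipschitz constant on the sphere. Matrix valued test functions are treated entry by entry. For a matrix $W\geq0$ put
$$\widehat Q(W)=\E\,Q(W^{1/2}\mathbf z),$$
where $\mathbf z$ is a standard complex Gaussian vector. For $Q(v)=vv^*$ we have $\widehat Q(W)=W$. With a constant depending only on $J$,
\begin{align}
|Q(v)-Q(v')|&\leq C\|Q\|\,(|v|+|v'|)\,|v-v'|,\label{lipQ}\\
|\widehat Q(W)-\widehat Q(W')|&\leq C\|Q\|\,(|W|+|W'|)^{1/2}\,|W-W'|^{1/2}.\label{holQ}
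\end{align}
The second bound follows from the first and from $|W^{1/2}-W'^{1/2}|\leq|W-W'|^{1/2}$.
\end{itemize}

\section{The construction and precise statements}

We assume $n\geq3$ until the end of Section \ref{sec.limit}.

\subsection{The approximating flows}

\begin{definition}
A pair $p=(\omega,\Phi)\in\cP$ is a {\rm twist} if $\Phi$ is a trigonometric polynomial and there are coordinates $(\theta,x,y)\in\T\times\T\times\T^{n-2}$, given by a matrix in $GL(n,\Z)$, in which $\omega=q^{-1}\partial_\theta$ with $q>0$ and
$$\tau=q\int_\T\Phi\,d\theta$$
is a nonconstant function of $x$ alone.
\end{definition}

\begin{lemma}\label{dense}
Twists are dense in $\cP$.
\end{lemma}

\begin{proof}
Approximate $\Phi$ by a trigonometric polynomial. Then approximate $\omega$ by a nonzero rational vector orthogonal to none of its nonzero frequencies. In suitable coordinates $\omega=q^{-1}\partial_\theta$, and $\int\Phi\,d\theta$ is constant. Add a small multiple of $\cos2\pi x$ to $\Phi$.
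\end{proof}

\subsection{The spectral densities of a twist}

The orbits of a twist are the $\theta$-circles, and they have period $\tau(x)$. Write
$$\vphi:=q\Phi=\tau+\partial_\theta G,$$
with $G$ a real trigonometric polynomial. The angle $\vartheta=\theta+G/\tau$ moves with speed $1/\tau$, and $d\mu_p=q^{-1}\tau\,d\vartheta\,dx\,dy$. Expand
\begin{equation}\label{Fl}
F=\sum_{l\in\Z}F_l(x,y)e(l\vartheta),\qquad F_l=\frac1\tau\int_\T F\vphi\;e(-l\theta-lG/\tau)\,d\theta .
\end{equation}
Up to a scalar of modulus one, $F_l$ is the $l$-th Fourier coefficient of the periodic function $t\mapsto F(T_p^tz)$. The operator $A_p$ multiplies the $l$-th term by $l/\tau$. For $\lambda>0$ and $l\geq1$ put
$$\Sigma(\lambda)=\{(l,x): l\geq1,\ x\in[0,1),\ \lambda\tau(x)=l\},\qquad a_l=\Big(\frac{\tau^3}{q\,l\,|\tau'|}\Big)^{1/2}F_l .$$
The cardinality of $\Sigma(\lambda)$ is bounded on each band. For a test function $Q$ define
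$$W^p_{F,Q}(\lambda)=\sum_{(l,x)\in\Sigma(\lambda)}\int Q(a_l(x,y))\,dy .$$
The change of variable $\lambda=l/\tau(x)$ gives, for Borel sets $E\subset(0,\infty)$,
\begin{equation}\label{push}
\int_EW^p_{F,Q}\,d\lambda=\sum_{l\geq1}\int\one_E(l/\tau)\,Q(F_l)\,d\mu_p .
\end{equation}
For $Q(v)=vv^*$ we write $W_F^p$. Thus $\sigma_F^p$ is absolutely continuous on $(0,\infty)$, with density $W^p_F$. From \eqref{lipQ}, \eqref{push} and Parseval's identity we get
\begin{equation}\label{stable}
\|W^p_{F,Q}-W^p_{F',Q}\|_{L^1}\leq C\|Q\|\,(\|F\|_p+\|F'\|_p)\,\|F-F'\|_p ,
\end{equation}
where $C$ does not depend on the twist.

We say that $p$ {\it covers} a band $K$ if $\Sigma(\lambda)\neq\emptyset$ for all $\lambda\in K$. A {\it weight} is a sequence $c=(c_l)_{l\geq1}$ of measurable functions of $(x,y)$ with values in $[-\frac12,\frac12]$. We set
$$W_F^{p,c}(\lambda)=\sum_{(l,x)\in\Sigma(\lambda)}\int(c_l\,a_la_l^*)(x,y)\,dy ,$$
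so that $-\frac12W_F^p\leq W_F^{p,c}\leq\frac12W_F^p$.

\subsection{Oscillations of the densities}

A sequence of measurable functions $u_\nu:K\to[-1,1]$ is {\it oscillating} if $u_\nu\to0$ and $u_\nu^2\to\frac12$ in the weak-$*$ topology of $L^\infty(K)$. All our perturbations come from the following statement.

\begin{proposition}\label{osc}
Let $p$ be a twist, $K$ a band, $F\in(L^2)^J$ and $c$ a weight. There are twists $p_\nu=(\omega_\nu,\Phi_\nu)\to p$ covering $K$, and an oscillating sequence $u_\nu$, such that for every test function $Q$
$$\big\|W^{p_\nu}_{F,Q}-\widehat Q\big(W^p_F+u_\nu W_F^{p,c}\big)\big\|_{L^1(K)}\longrightarrow0 .$$
In particular $W_F^{p_\nu}-W_F^p-u_\nu W_F^{p,c}\to0$ in $L^1(K)$. Moreover, each $k\in\Z^n\setminus\{0\}$ satisfies $k\cdot\omega_\nu\neq0$ for $\nu$ large.
\end{proposition}

\subsection{Systems of generators}

\begin{definition}
Let $E_1,\ldots,E_J$ be measurable subsets of a band. A {\rm system of type} $(E_1,\ldots,E_J)$ is a pair $(p,F)$, where $p$ is a twist and
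$$\sigma_F^p=\diag(\one_{E_1},\ldots,\one_{E_J})\,d\lambda .$$
Its {\rm support} is $E=\bigcup E_i$. Neighborhoods are taken in $\cP\times(L^2)^J$.
\end{definition}

The next two propositions perturb a system without changing its type. The first gathers on a small set the spectral mass of a given function that lies outside the support. The second absorbs into $\cC_p(F)$ the mass that lies on the support.

\begin{proposition}\label{concentrate}
Let $(p,F)$ be a system with support $E$, let $\sigma_g^p$ be carried by a band $K_0$, and let $\delta>0$. In every neighborhood of $(p,F)$ there is a system $(p',F')$ of the same type with the following properties. The twist $p'$ covers a band containing $K_0\cup E$, and there is a set $Z\subset K_0\setminus E$ with $|Z|<\delta$ such that
$$\sigma_g^{p'}(X)\leq\sigma_g^p(X\cap E)+\delta\quad\text{for every Borel set }X\subset\R\setminus Z .$$
\end{proposition}

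\begin{proposition}\label{absorb}
Let $(p,F)$ be a system with support $E$, let $g\in L^2$ and $\delta>0$. In every neighborhood of $(p,F)$ there is a system $(p',F')$ of the same type such that
$$d(p',F',g)<\sigma_g^p(\R\setminus E)^{1/2}+\delta .$$
\end{proposition}

\section{Fourier coefficients along long orbits. Proof of Proposition \ref{osc}}

\subsection{Preliminary choices}

It is enough to find, for any prescribed error and any finite set of vectors $k\neq0$, a sequence of twists $p_H\to p$ and an oscillating sequence $u_H$ for which the conclusions hold within that error, for all large $H$ and all $Q$ with $\|Q\|\leq1$. The proposition then follows by a diagonal argument, since the weak-$*$ topology is metrizable on bounded sets.

Partition $K$ into intervals $\Lambda_0,\ldots,\Lambda_{R-1}$ of length less than $1/\max\tau$, and define $r(\lambda)$ by $\lambda\in\Lambda_{r(\lambda)}$. Let $\cX\subset\T$ be the finite set consisting of $0$, the critical points of $\tau$, and the points $x$ at which some $l/\tau(x)$ is an endpoint of some $\Lambda_r$.

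Only finitely many $l$ occur in $\Sigma(\lambda)$ for $\lambda\in K$. By \eqref{holQ} and \eqref{stable}, we may approximate $F$ in $L^2$ and the $c_l$ in measure. So we assume that $F$ is smooth and vanishes for $x$ near $\cX$, and that the $c_l$ are continuous. The $a_l$ are then smooth, and $W:=W_F^p$ and $W^c:=W_F^{p,c}$ are bounded on $K$. In this section $C$ depends only on $p,K,R,F$.

Fix $\eps\in(0,1)$. Choose a primitive vector $\mathbf e\in\Z^{n-2}$ that is orthogonal to no nonzero integer vector in a large ball. Take integral coordinates $y=(y_1,y')$ in which $\mathbf e=\partial_{y_1}$. If the ball is large enough, approximation by trigonometric polynomials gives, for all $x,y'$ and the relevant $l$,
\begin{equation}\label{equi}
\Big|\int\Psi(x,y_1,y')\,dy_1-\int\Psi(x,y)\,dy\Big|\leq\eps\qquad\text{for }\Psi=a_la_l^*\text{ and }\Psi=c_la_la_l^* .
\end{equation}
For $n=3$ this choice is void. The other parameters will be chosen in the following order: a real number $L$, an integer $M$ with a trigonometric polynomial $B$, an integer $N$, and finally the integer $H$.

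\subsection{Random delays}

Put $y^{j,x}=y+\frac{j+x}M\mathbf e$. For a real function $B$ on $\T\times\T^{n-2}\times\T$, consider
\begin{equation}\label{Y}
Y(y,\zeta)=\frac1{\sqrt M}\sum_{(l,x)\in\Sigma(\lambda)}\ \sum_{j=0}^{M-1}e\big(\alpha_{l,x}-j\xi-\lambda B(x,y^{j,x},\zeta)\big)\,a_l(x,y^{j,x}).
\end{equation}
Here $\lambda\in K$, $\xi\in M^{-1}\Z$ and the real numbers $\alpha_{l,x}$ are parameters. This sum will approximate the Fourier coefficients of $F$ along the new orbits.

\begin{lemma}\label{random}
For every large multiple $M$ of $2^R$ there is a real trigonometric polynomial $B$ such that, for all $\lambda,\xi,\alpha$ and $\|Q\|\leq1$,
$$\Big|\iint Q(Y)\,dy\,d\zeta-\widehat Q\Big(W(\lambda)+\cos(2\pi2^{r(\lambda)}\xi)\,W^c(\lambda)\Big)\Big|\leq C\sqrt\eps .$$
\end{lemma}

\begin{proof}
We first construct a bounded measurable $B$. View $(\T,d\zeta)$ as a probability space. Take independent variables $\beta_{I,i}$ and $\beta_{I,i,r}$, uniform on $[0,1]$, where $I$ runs over the components of $\T\setminus\cX$, $0\leq i<M/2^R$ and $0\leq r<R$. Put $\hat y_i=(2^Ri/M,y')$.

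For $x\in I$ and each $r$ there is at most one $l$ with $l/\tau(x)\in\Lambda_r$, and it does not depend on $x\in I$. If it exists, let $\gamma_{i,r}=\gamma_{i,r}(x,y',\zeta)$ be the image of $\beta_{I,i,r}$ under the inverse distribution function of the probability density
$$t\longmapsto1+2c_l(x,\hat y_i)\cos(2\pi lt),\qquad t\in[0,1].$$
Otherwise let $\gamma_{i,r}=\beta_{I,i,r}$. These variables are continuous in $x\in I$. For $(l,x)\in\Sigma(\lambda)$ we have
\begin{equation}\label{moments}
\E\,e(-l\gamma_{i,r})=\begin{cases}c_l(x,\hat y_i)&\text{if }r=r(\lambda),\\0&\text{otherwise.}\end{cases}
\end{equation}
For $x\in I$ and $y_1\in[0,1)$, write $\lfloor My_1\rfloor=2^Ri+\sum_{r<R}d_r2^r$ with $d_r\in\{0,1\}$, and set
$$B(x,y,\zeta)=\tau(x)\Big(\beta_{I,i}+\sum_{r<R}d_r\gamma_{i,r}\Big).$$

Fix $y$. We have $\lfloor My_1^{j,x}\rfloor\equiv j+\lfloor My_1+x\rfloor$ modulo $M$. Since $M\xi\in\Z$, we may use this integer as the index of summation in \eqref{Y}, at the cost of changing $\alpha_{l,x}$. Sum over the digits $d_r$ and use $\lambda\tau(x)=l$. This gives $Y=\sum_iY_i$ with
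$$Y_i=\sqrt{\frac{2^R}M}\sum_{(l,x)\in\Sigma(\lambda)}e(\alpha_{l,x,i}-l\beta_{I(x),i})\Big[a_l(x,\hat y_i)\prod_{r<R}\frac{1+e(-2^r\xi-l\gamma_{i,r})}{\sqrt2}+O(M^{-1})\Big].$$
Here $I(x)$ is the component containing $x$; points of $\cX$ contribute nothing. The phases $\alpha_{l,x,i}$ are not random, and the brackets are independent of the variables $\beta_{I,i}$.

The $Y_i$ are independent and $|Y_i|\leq CM^{-1/2}$. As all $l$ are positive, averaging over the $\beta_{I,i}$ gives $\E Y_i=0$ and $\E\,Y_iY_i^{T}=0$. Two distinct elements of $\Sigma(\lambda)$ have different $l$ or different $I(x)$, because $\tau$ is monotone on each $I$. So the cross terms of $\E\,Y_iY_i^*$ vanish too. By \eqref{moments}, the expected squared modulus of the product is
$$\prod_{r<R}\Big(1+{\rm Re}\big(e(-2^r\xi)\,\E\,e(-l\gamma_{i,r})\big)\Big)=1+c_l(x,\hat y_i)\cos(2\pi2^{r(\lambda)}\xi).$$
The sum over $i$ is a Riemann sum in $y_1$. By \eqref{equi}, for $M$ large,
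$$\big|\E\,YY^*-W(\lambda)-\cos(2\pi2^{r(\lambda)}\xi)W^c(\lambda)\big|\leq C\eps .$$

We claim that $\E\,Q(Y)-\widehat Q(\E\,YY^*)\to0$ as $M\to\infty$, uniformly in $y,\lambda,\xi,\alpha,Q$. From any sequence of these data, extract a subsequence along which the covariances converge and $Q$ converges uniformly on the sphere. Lindeberg's central limit theorem gives convergence in law to the complex Gaussian with the limit covariance. Since $\E|Y|^4\leq C$, the expectations of $Q(Y)$ converge as well. This proves the claim. With \eqref{holQ} we get the required estimate for our measurable $B$.

Now keep $M$ fixed. The map $x\mapsto B(x,\cdot,\cdot)\in L^1(dy\,d\zeta)$ is bounded, and continuous off $\cX$. Hence the Fej\'er means of $B$ converge to $B$ in $L^1(dy\,d\zeta)$, uniformly for $x$ in compact subsets of $\T\setminus\cX$. The $a_l$ vanish near $\cX$ and $|Y|\leq C\sqrt M$. So replacing $B$ by a Fej\'er mean of high order changes $\iint Q(Y)$ by less than $\eps$, for all values of the parameters.
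\end{proof}

\subsection{The perturbed flow}

Let $M,B$ be as in Lemma \ref{random}. Put
$$h=MH,\qquad v=M\partial_x+\partial_{y_1},\qquad V=h\partial_\theta+v,\qquad w=My_1-x,$$
$$b=B(x,y,Nw),\qquad s=L\cos(2\pi N^2w).$$
Define $p_H=(\omega_H,\Phi_H)$ by
$$\omega_H=\frac V{qh},\qquad q\Phi_H=\vphi_H:=\vphi+\frac{v(G+b)+s}h .$$
The numerator is a trigonometric polynomial that does not depend on $H$. Hence $p_H\in\cP$ for $H$ large, and $p_H\to p$. Since $\partial_\theta b=0$,
\begin{equation}\label{cob}
h\vphi_H=h\tau+V(G+b)+s .
\end{equation}
The functions $(y_1,w,\theta-hy_1,y')$ form an integral coordinate system in which $V$ is the first coordinate field. By \eqref{cob} the new period is
$$\tau_H=h\bar\tau+s,\qquad\bar\tau=\int_\T\tau\,dx .$$
It is a nonconstant function of $w$, so $p_H$ is a twist. It covers $K$ as soon as $L\min K\geq1$. For $k=(k_\theta,k_x,k_y)$ we have $k\cdot V=k_\theta MH+k_xM+k_y\cdot\mathbf e$. This is nonzero for all $k$ in our finite set, provided that the ball used to choose $\mathbf e$, then $M$, and then $H$ are large.

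\begin{lemma}\label{phase}
Let $z=(\theta,0,y)$, and let $k$ be an integer with $\lambda:=k/\tau_H(z)\in K$. Up to a scalar of modulus one, the $k$-th Fourier coefficient of $t\mapsto F(T^t_{p_H}z)$ is
$$\frac{\sqrt{qh}}{\tau_H(z)}\Big(Y(y,NMy_1)+O(H^{-1/2})\Big).$$
Here $\xi=k/M$, and the phases $\alpha_{l,x}$ depend on $z$ only through $\theta$ and $s(z)$. The error is uniform in $z$ and $k$.
\end{lemma}

\begin{proof}
Parametrize the orbit by
$$z^{j,x}=z+\tfrac{j+x}MV=(\theta+Hx,\,x,\,y^{j,x}),\qquad0\leq j<M,\quad0\leq x<1 .$$
Along it, $s$ and $\zeta:=Nw=NMy_1$ are constant, and $dt=H\vphi_H\,dx$. Let $\Theta(x)=\int_0^x\tau$. By \eqref{cob}, the point $z^{j,x}$ is reached at time
$$t=j\tau_H/M+H\Theta(x)+xs/M+(G+b)(z^{j,x})-(G+b)(z).$$
Up to the factor $e(\lambda(G+b)(z))$, the Fourier coefficient is therefore
$$\frac H{\tau_H}\sum_{j=0}^{M-1}e(-jk/M)\int_0^1\big(F\vphi_H\,e(-\lambda G)\big)(z^{j,x})\;e\Big(-\lambda\big[H\Theta(x)+\tfrac{xs}M+B(x,y^{j,x},\zeta)\big]\Big)dx .$$
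Replacing $\vphi_H$ by $\vphi$ changes each integral by $O(1/H)$. Expand
$$F\vphi\,e(-\lambda G)=\sum_{l\in\Z}U_l(\lambda,x,y)\,e(l\theta).$$
The $l$-th term gives an oscillatory integral with phase $H(lx-\lambda\Theta(x))$. Its amplitude vanishes near $\cX$. The derivatives of the amplitude are bounded independently of $H,z,k$ and decrease rapidly in $l$.

If $l\leq0$ or $l>1+\max K\max\tau$, then $|l-\lambda\tau|$ is bounded below. One integration by parts shows that these terms add up to $O(1/H)$. For the other $l$, the critical points are the $x$ with $(l,x)\in\Sigma(\lambda)$. The second derivative $-\lambda\tau'$ is bounded away from zero near the support of the amplitude. By the stationary phase formula with parameters \cite[Section 7.7]{H}, the integral is, up to a uniform $O(1/H)$, the sum over these points of
$$\frac{U_l(\lambda,x,y^{j,x})}{\sqrt{H\lambda|\tau'(x)|}}\;e\big(\alpha_{l,x}-\lambda B(x,y^{j,x},\zeta)\big),$$
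where
$$\alpha_{l,x}=l\theta+H(lx-\lambda\Theta(x))-\lambda xs/M-\tfrac18\,{\rm sgn}\,\tau'(x).$$
At such a point $\lambda=l/\tau$, so $U_l=\tau F_l$ by \eqref{Fl}. The fraction above is then $\sqrt{q/H}\,a_l(x,y^{j,x})$, and the lemma follows.
\end{proof}

\subsection{The new densities}

Apply \eqref{push} to $p_H$. The integrands are constant on orbits, so we may replace $\Phi_H$ by its orbit average $\tau_H/qh$. We may then integrate over the section $\{x=0\}$, since translations along $V$ permute the sections $\{x={\rm const}\}$ and preserve their Haar measures. For $E\subset K$, Lemma \ref{phase} gives
\begin{equation}\label{new}
\int_EW^{p_H}_{F,Q}\,d\lambda=\sum_{k\geq1}\iint\one_E(k/\tau_H)\Big(Q\big(Y(y,NMy_1)\big)+O(H^{-1/2})\Big)\frac{d\theta\,dy}{\tau_H}.
\end{equation}
On this section $\tau_H=h\bar\tau+L\cos2\pi\eta$, where $\eta=N^2My_1\in\T$.

{\it Choice of $L$.} Let $\varrho$ be the density of the law of $\cos2\pi\eta$. The sum over $k$ of the images of $d\eta/\tau_H$ under $\eta\mapsto k/\tau_H$ has density
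$$D_H(\lambda)=\frac1{\lambda L}\sum_k\varrho\Big(\frac{k/\lambda-h\bar\tau}L\Big).$$
This is a Riemann sum of mesh $1/\lambda L$. If $\varrho$ is replaced by a continuous function supported in $[-1,1]$, the sum tends to the integral of that function as $L\to\infty$, uniformly in $h$ and $\lambda\in K$. At most $\tau_H\max K$ integers $k$ satisfy $k/\tau_H\in K$. So the linear map $\varrho\mapsto D_H$ has norm at most $\max K$ from $L^1[-1,1]$ to $L^1(K)$. We can therefore fix $L\geq1/\min K$ such that
\begin{equation}\label{flat}
\|D_H-1\|_{L^1(K)}\leq\eps\qquad\text{whenever }h\bar\tau>L .
\end{equation}

{\it Choice of $M$ and $B$.} Take them from Lemma \ref{random}, with $M\geq2^RL/\eps$. The sequence
$$u_H(\lambda)=\cos\big(2\pi2^{r(\lambda)}H\bar\tau\lambda\big)$$
is oscillating. For $\lambda=k/\tau_H$ we have $\xi=k/M=H\bar\tau\lambda+\lambda s/M$. Hence $\cos(2\pi2^{r(\lambda)}\xi)$ differs from $u_H(\lambda)$ by at most $C\eps$.

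{\it Choice of $N$.} Fix $\theta$, $k$ and $\eta$ in \eqref{new}. This fixes $\lambda,\xi,\alpha$, and $y$ is uniformly distributed on $\{N^2My_1=\eta\}$. As $N\to\infty$, the point $(y,NMy_1)$ becomes equidistributed in $\T^{n-2}\times\T$, uniformly in $\eta$. Indeed, every nontrivial character has average zero for large $N$, because $N^2M$ does not divide $m_1+m_2NM$ when $(m_1,m_2)\neq0$ is fixed. The functions $(y,\zeta)\mapsto Q(Y(y,\zeta))$ form a bounded equicontinuous family as $\lambda,\xi,\alpha,Q$ vary. So we can fix $N$, independently of $H$, such that the conditional average of $Q(Y(y,NMy_1))$ is always within $\eps$ of $\iint Q(Y)\,dy\,d\zeta$.

For $H$ large, \eqref{new}, Lemma \ref{random} and \eqref{holQ} now give
$$\big|W^{p_H}_{F,Q}-D_H\,\widehat Q(W+u_HW^c)\big|\leq C\sqrt\eps\,D_H\qquad\text{a.e. on }K .$$
By \eqref{flat}, $\|W^{p_H}_{F,Q}-\widehat Q(W+u_HW^c)\|_{L^1(K)}\leq C\sqrt\eps$. This proves Proposition \ref{osc}. \hfill$\Box$

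\section{From oscillating densities to cyclic vectors. Proofs of Propositions \ref{concentrate} and \ref{absorb}}

\subsection{Restoring the type of a system}

\begin{lemma}\label{normalize}
Let $p$ be a twist covering $K$, let $E_1,\ldots,E_J\subset K$ and $D=\diag(\one_{E_i})$. For every $F\in(L^2)^J$ there is a system $(p,F')$ of type $(E_1,\ldots,E_J)$ with
$$\|F'-F\|_p^2\leq J\,\|W_F^p-D\|_{L^1(K)}+\tr\sigma_F^p(\R\setminus K).$$
Moreover, every system $(p,(f_1,\ldots,f_{J-1}))$ of type $(E_1,\ldots,E_{J-1})$ can be extended by one function to a system of type $(E_1,\ldots,E_J)$.
\end{lemma}

\begin{proof}
The amplitudes $(a_l(x,\cdot))_{(l,x)\in\Sigma(\lambda)}$ identify the range of $\one_K(A_p)$ with the direct integral over $K$ of the spaces $L^2(\T^{n-2})^{\Sigma(\lambda)}$. These have infinite dimension, since $n\geq3$ and $p$ covers $K$. So the range is $L^2(K,\ell^2)$, with $A_p$ acting as multiplication by $\lambda$.

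Let $S(\lambda):\C^J\to\ell^2$ have as columns the values of the $\one_K(A_p)f_i$. Then $S^*S$ is the complex conjugate of $W_F^p$. Write $S=O(S^*S)^{1/2}$, where $O(\lambda):\C^J\to\ell^2$ is a measurable family of isometries. It is obtained from the polar decomposition, completed on the kernel by the Gram--Schmidt process. The columns of $OD$ define $F'$ of the required type. Since $D=D^{1/2}$, the Hilbert--Schmidt norm satisfies
$$\|S-OD\|_{HS}^2\leq J\,|(S^*S)^{1/2}-D^{1/2}|^2\leq J\,|W_F^p-D| .$$
This gives the estimate. For the last assertion apply the construction with $f_J=0$. The first $J-1$ columns of $S$ and $OD$ then coincide.
\end{proof}

We index the components of $(g,F)$ by $0,1,\ldots,J$.

\begin{corollary}\label{restore}
Let $(p,F)$ be a system with support in $K$, and $g\in L^2$. Suppose that twists $p_\nu\to p$ cover $K$ and that
\begin{equation}\label{step}
W^{p_\nu}_{(g,F)}-W^p_{(g,F)}-u_\nu\Delta\longrightarrow0\quad\text{in }L^1(K),
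\end{equation}
where $\Delta_{ij}=0$ for $i,j\geq1$. Then there are systems $(p_\nu,F_\nu)\to(p,F)$ of the same type, and \eqref{step} remains true with $W^{p_\nu}_{(g,F_\nu)}$ as its first term.
\end{corollary}

\begin{proof}
We have $W_F^{p_\nu}\to D$ in $L^1(K)$ and $\|F\|_{p_\nu}^2\to\|F\|_p^2=\int_K\tr D$. Hence $\tr\sigma_F^{p_\nu}(\R\setminus K)\to0$. Apply Lemma \ref{normalize} and \eqref{stable}.
\end{proof}

\subsection{Proof of Proposition \ref{concentrate}}

Let $K$ be a band containing $K_0\cup E$, and $\Omega=K_0\setminus E$. Consider any system $(p',F')$ of the given type, and put $\rho'=W_g^{p'}$. Apply Proposition \ref{osc} at $p'$ to $(g,F')$, with the weight $c_l=\frac12\one_\Omega(l/\tau)$. The weighted density is $\frac12\one_\Omega W^{p'}_{(g,F')}$, and its entries with $i,j\geq1$ vanish. Corollary \ref{restore} gives systems of the same type that converge to $(p',F')$ and cover $K$, for which the densities $\rho_\nu$ of $g$ satisfy
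$$\rho_\nu-(1+\tfrac12u_\nu\one_\Omega)\rho'\longrightarrow0\quad\text{in }L^1(K).$$
So $\rho_\nu\to\rho'$ in $L^1(E)$ and $\int_\Omega\rho_\nu\to\int_\Omega\rho'$. The total spectral mass of $g$ converges, hence so does its mass outside $E\cup\Omega$. Since $\sqrt{1+t}\leq1+t/2-t^2/16$ for $|t|\leq\frac12$, we also have
$$\limsup_\nu\int_\Omega\sqrt{\rho_\nu}\leq\frac{127}{128}\int_\Omega\sqrt{\rho'} .$$

Let $\eta=\delta/(3|K|)$. Start from $(p,F)$ and repeat this operation finitely many times, each time with $\nu$ large. We reach a system $(p',F')$ in the given neighborhood such that
$$\|\rho'-W_g^p\|_{L^1(E)}<\frac\delta3,\qquad\sigma_g^{p'}\big(\R\setminus(E\cup\Omega)\big)<\frac\delta3,\qquad\int_\Omega\sqrt{\rho'}<\delta\sqrt\eta .$$
The set $Z=\{\lambda\in\Omega:\rho'(\lambda)>\eta\}$ has measure less than $\delta$, and $\int_{\Omega\setminus Z}\rho'\leq\delta/3$. The conclusion follows. \hfill$\Box$

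\subsection{A uniform gain}

\begin{lemma}\label{gain}
Let $(p,F)$ be a system with support $E$. Suppose that $g\perp\cC_p(F)$ and that $\sigma_g^p$ is carried by $E$. There are systems $(p_\nu,F_\nu)\to(p,F)$ of the same type such that
$$\sigma_g^{p_\nu}(\R\setminus E)\to0,\qquad\limsup_\nu d(p_\nu,F_\nu,g)^2\leq\frac{59}{60}\|g\|_p^2 .$$
\end{lemma}

\begin{proof}
We may assume $g\neq0$. Let $K\supset E$ be a band. We have
$$W:=W^p_{(g,F)}=\diag(\rho,\one_{E_1},\ldots,\one_{E_J}),\qquad\int_E\rho=\|g\|_p^2 .$$
Put $m_0=\sum_i\one_{E_i}$. For $v=(v_0,\ldots,v_J)$ write $v_+=v_1+\cdots+v_J$. For $\delta>0$ define
$$\chi(v)=\frac{{\rm Re}(v_0\overline{v_+})}{2|v_0||v_+|+\delta|v|^2},\qquad\chi(0)=0,\qquad Q(v)=\chi(v)\,vv^* .$$
Then $|\chi|\leq\frac12$, $\chi(zv)=\chi(v)$ for $z\in\C\setminus\{0\}$, and $Q$ is a test function. Let $\Delta=\widehat Q(W)$.

The Gaussian law of covariance $W(\lambda)$ is invariant under $v_0\mapsto-v_0$, while $\chi$ changes sign. Therefore
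\begin{equation}\label{odd}
\Delta_{00}=0,\qquad\Delta_{ij}=0\quad(i,j\geq1).
\end{equation}
Under this law $v_0$ and $v_+$ are independent complex Gaussians of variances $\rho$ and $m_0$. The argument of $v_0\overline{v_+}$ is uniform and independent of its modulus. So, as $\delta\to0$,
$$\beta:=\sum_{i\geq1}\Delta_{0i}=\E\big(\chi(v)v_0\overline{v_+}\big)\longrightarrow\frac14\,\E|v_0|\;\E|v_+|=\frac\pi{16}\sqrt{\rho\,m_0}.$$
Since $(\pi/16)^2>1/30$, Fatou's lemma allows us to fix $\delta$ with
\begin{equation}\label{thirty}
\int_E\frac{|\beta|^2}{m_0}\geq\frac1{30}\|g\|_p^2 .
\end{equation}

We apply Proposition \ref{osc} twice to $\tilde F=(g,F)$. With the zero weight we get twists $p'$ arbitrarily close to $p$, for which $W^{p'}_{\tilde F}$ and $W^{p'}_{\tilde F,Q}$ are arbitrarily close in $L^1(K)$ to $W$ and $\Delta$. At such a twist take the weight $c_l=\chi(\tilde F_l)$. Then $W^{p',c}_{\tilde F}=W^{p'}_{\tilde F,Q}$. A second application, followed by a diagonal choice, gives twists $p_\nu\to p$ covering $K$ and an oscillating sequence $u_\nu$ that satisfy \eqref{step}. By \eqref{odd}, Corollary \ref{restore} provides systems $(p_\nu,F_\nu)$.

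As $\Delta_{00}=0$, we have $\sigma_g^{p_\nu}(E)\to\|g\|_p^2$. This proves the first assertion.

Let $f_\nu$ be the sum of the components of $F_\nu$. Its spectral measure is $m_0\,d\lambda$. The cross density $\beta_\nu$ of $g$ and $f_\nu$ satisfies $\beta_\nu-u_\nu\beta\to0$ in $L^1(K)$. The projection of $g$ on the cyclic space of $f_\nu$ has squared norm $\int_E|\beta_\nu|^2/m_0$. Use the inequality
$$|\beta_\nu|^2\geq u_\nu^2|\beta|^2-2|\beta|\,|\beta_\nu-u_\nu\beta|$$
on the set $\{|\beta|\leq t\}$, and let $\nu\to\infty$ and then $t\to\infty$. By \eqref{thirty}, the lower limit of the squared norm of the projection is at least $\|g\|_p^2/60$.
\end{proof}

\subsection{Proof of Proposition \ref{absorb}}

All systems here are of the given type. Let $d_*(p,F,g)$ be the supremum, over neighborhoods of $(p,F)$, of the infimum of $d(p',F',g)$ over the systems in the neighborhood. It is lower semicontinuous in $(p,F)$. By (C3), it does not change when an element of $\cC_p(F)$ is added to $g$.

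Let $\kappa\in[0,1]$ be the least constant such that $d_*(p,F,g)\leq\kappa\|g\|_p$ for all systems $(p,F)$ and all $g$ with $\sigma_g^p$ carried by $E$. An arbitrary $g$ is the sum of $\one_{\R\setminus E}(A_p)g$, an element of $\cC_p(F)$, and a function of norm at most $d(p,F,g)$ whose spectral measure is carried by $E$. Hence
\begin{equation}\label{kappa}
d_*(p,F,g)\leq\kappa\,d(p,F,g)+\sigma_g^p(\R\setminus E)^{1/2}.
\end{equation}
In the definition of $\kappa$ it suffices to consider $g\perp\cC_p(F)$. For such $g$, apply \eqref{kappa} to the systems of Lemma \ref{gain}:
$$d_*(p,F,g)\leq\liminf_\nu d_*(p_\nu,F_\nu,g)\leq\kappa\sqrt{59/60}\,\|g\|_p .$$
Thus $\kappa=0$, and \eqref{kappa} is the required statement. \hfill$\Box$

\section{Prescribed multiplicity. Proof of Theorems \ref{main} and \ref{general}}\label{sec.limit}

Theorem \ref{main} is the case $m\geq1$ of Theorem \ref{general}(a). We prove the two parts of Theorem \ref{general} together.

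\subsection{The list of spectral sets}

We keep a countable list of sets, each contained in a band. Repetitions and empty sets are allowed. In case (a) the initial list consists of the sets
$$\{m\geq i\}\cap[2^k,2^{k+1}),\qquad i\geq1,\quad k\in\Z .$$
Their indicator functions add up to $m$ on $(0,\infty)$.

In case (b) we view $m$ as a periodic function and take the same sets with $k\leq-2$, so that their indicator functions add up to $m$ on $(0,\frac12)$. We call the members with $i=1$ {\it basic}, and put $\varpi(\lambda)=\dist(\lambda,\Z)$. The following property will be maintained.
\begin{enumerate}
\item[$(*)$] Up to null sets, $\varpi$ maps the disjoint union of the basic members bijectively onto $(0,\frac12)$.
\end{enumerate}
In case (b) we also put $\eps=1$.

Let $\mathcal N=\{\frac12,1,\frac32,\ldots\}$. Choose a countable family of continuous functions $\psi$, each supported in a band disjoint from $\mathcal N$, with no common zero in $(0,\infty)\setminus\mathcal N$. Let $(g_j,\psi_j)$ run infinitely many times through each pair formed by an element of a countable dense subset of $L^2$ and one of these functions. Let $K_j$ be the band associated with $\psi_j$. Enumerate $\Z^n\setminus\{0\}$ as $(k_j)$.

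\subsection{The induction}

At each stage finitely many members of the list are {\it active}, and they form the type of a system $(p,F)$. We start with any twist and no active member. At the end of stage $j$ we want
\begin{equation}\label{open}
d\big(p,F,\psi_j(A_p)g_j\big)<\frac1j,\qquad\sigma^p_{g_j}(\mathcal N)<\frac1j,\qquad k_j\cdot\omega\neq0 .
\end{equation}
The middle condition holds for every twist. We show that the other two can be achieved while moving $p$ and the existing functions as little as we wish.

{\it Step 1.} We activate the $j$-th member of the initial list, in its present form, if it is not yet active. In case (a) we also activate finitely many members so that the active ones cover $K_j\cap\{m>0\}$. To do so, apply Proposition \ref{osc} with the zero weight, and Corollary \ref{restore}. This gives a nearby system with $k_j\cdot\omega\neq0$ that covers a band containing all these sets. Then add the new functions by Lemma \ref{normalize}. Call the result $(p^0,F^0)$, and put $g=\psi_j(A_{p^0})g_j$.

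{\it Step 2.} Apply Proposition \ref{concentrate} to $g$ and $K_j$, with a small $\delta<2^{-j-1}\eps$. We get a nearby system $(p',F')$ and a set $Z_j\subset K_j$, disjoint from the active members, with $|Z_j|<\delta$. Add $Z_j$ to the list as an active member, and add a corresponding function by Lemma \ref{normalize}.

In case (b) we also remove $\varpi^{-1}(\varpi Z_j)$ from all basic members, active or not, and then declare $Z_j$ basic. Since $\varpi$ is an isometry on $K_j$, property $(*)$ is preserved, and the total measure removed is $|Z_j|$. Each function $f_i$ is replaced by $\one_{E_i}(A_{p'})f_i$, where $E_i$ is its reduced set. This moves the family by at most $\sqrt\delta$ for $\|\cdot\|_{p'}$.

In both cases the new support $E'$ contains $Z_j$, and it contains the old support except for a set $X$ of measure less than $\delta$. Hence
$$\sigma_g^{p'}(\R\setminus E')\leq\sigma_g^{p^0}(X)+\delta .$$
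The measure $\sigma_g^{p^0}$ is absolutely continuous and was fixed before $\delta$. So the right side tends to zero with $\delta$.

{\it Step 3.} Apply Proposition \ref{absorb} to $g$. If $\delta$ and the moves in Steps 2 and 3 are small enough, the resulting system satisfies $d(p,F,g)<1/(2j)$ and $k_j\cdot\omega\neq0$. By (C2) it also satisfies $\|\psi_j(A_p)g_j-g\|_p<1/(2j)$. This gives \eqref{open}.

\subsection{The limit flow}

By (C1)--(C3), the conditions \eqref{open} define an open set of pairs $(p,F)$, where $F$ is the finite family present at the end of stage $j$. Start with any $r_0>0$. Choose $r_j\leq r_{j-1}/2$ such that these conditions hold in the closed ball of radius $r_j$ around the system of stage $j$. Require stage $j+1$ to move $p$ and the existing functions by less than $r_j/2$.

The parameters then converge to some $p=(\omega,\Phi)\in\cP$ within distance $r_0$ of the initial twist. By Lemma \ref{dense}, such limits are dense. Each function converges in $L^2$ to a function $f_i$, and the corresponding member of the list decreases to a set $E_i$. All the conditions \eqref{open} hold in the limit.

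The third condition shows that $\omega$ is minimal. So the flow is ergodic, and $\ker A_p$ consists of the constants. The second condition shows that $\mathcal N$ has no spectral mass. By (C1), the cyclic spaces of the $f_i$ are mutually orthogonal and $\sigma^p_{f_i}=\one_{E_i}d\lambda$. By the first condition, their direct sum contains the range of every $\psi_j(A_p)$. It is therefore the whole range of $\one_{(0,\infty)}(A_p)$. Complex conjugation gives the negative half-line. We conclude that, on functions of zero average, $A_p$ is unitarily equivalent to multiplication by $\lambda$ on
$$\bigoplus_iL^2(E_i\cup-E_i,\,d\lambda).$$

In case (a) no member was reduced. The sets $Z_j$ are pairwise disjoint and contained in $\{m=0\}$, because $Z_j$ avoids the members that are active after Step 1. The multiplicity function is thus $m+\one_Z$, where $Z=\bigcup_j(Z_j\cup-Z_j)$ has measure less than $\eps$.

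In case (b), almost every point of $(0,\frac12)$ lies in only finitely many of the sets $\varpi Z_j$, by the Borel--Cantelli lemma. So $(*)$ holds for the limit sets, and $\sum_i\one_{\varpi E_i}=m$ almost everywhere on $(0,\frac12)$. Each $E_i$ lies between two consecutive multiples of $\frac12$. Reduction modulo $1$ therefore identifies $L^2(E_i\cup-E_i)$ with $L^2(\varpi E_i\cup-\varpi E_i)\subset L^2(\T)$, and the time-one map acts as multiplication by $e(\lambda)$. Its maximal spectral type is Lebesgue and its multiplicity function is $m$. \hfill$\Box$

\section{Obstructions in the analytic category. Proof of Theorem \ref{obstruction}}

In this section $n$ and $\omega$ are arbitrary, and $\Phi=\sum_k\Phi_ke(k\cdot z)$ is strictly positive and real analytic. Put
$$S_r(z)=\int_0^r\Phi(z+t\omega)\,dt,\qquad\text{so that}\qquad T^{S_r(z)}z=z+r\omega .$$
We use the propagation of smallness from measurable sets (\cite{V}; see \cite[Theorem 3]{AE}) in the following form. {\it For all $\rho,C_0,\delta>0$ there are $C,\gamma>0$ with this property. If a function $u$ on $\T^n$ extends holomorphically to $|{\rm Im}\,z|<\rho$ with $|u|\leq C_0$, and $X\subset\T^n$ has measure at least $\delta$, then}
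\begin{equation}\label{small}
\sup_{\T^n}|u|\leq C\big(\sup_X|u|\big)^\gamma .
\end{equation}

\subsection{Eigenvalues force rigidity}

Part (a) of Theorem \ref{obstruction} follows from the next two lemmas.

\begin{lemma}
If the flow has a nonzero eigenvalue, there are $C,\kappa>0$ such that
\begin{equation}\label{coef}
|\Phi_k|\leq C|k\cdot\omega|^\kappa\qquad\text{for all }k\neq0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $f\neq0$ be an $L^2$ eigenfunction with eigenvalue $\lambda\neq0$. The substitution $t=S_r(z)$ and continuity in $L^2$ give $f(\cdot+r\omega)=e(\lambda S_r)f$ for every $r$. The translates of $f$ form a compact subset of a sphere in $L^2$. So $e(\lambda S_r)$ cannot tend to zero weak-$*$ along any sequence.

We claim that there is $\delta>0$ such that $X_{r,i}=\{|\partial_iS_r|\leq r^{2/3}\}$ has measure at least $\delta$, for all $i$ and all large $r$. Let $\chi\in C^1(\T^n)$ and $\ell=r^{-3/5}$. Consider the average of $\chi\,e(\lambda S_r)$ over the segment of length $\ell$ issued from $z$ in the $i$-th direction. Since $|\partial_i^2S_r|\leq Cr$, freezing $\chi$ and linearizing $S_r$ changes this average by $O(\ell+r\ell^2)=O(r^{-1/5})$. For $z\notin X_{r,i}$ the linearized average is $O(\ell^{-1}r^{-2/3})=O(r^{-1/15})$. Integration in $z$ gives
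$$\int\chi\,e(\lambda S_r)\,dz=O\big(|X_{r,i}|+r^{-1/15}\big),$$
and the claim follows.

The functions $\partial_iS_r/r$ are uniformly bounded on a fixed complex strip. By \eqref{small}, there is $\kappa>0$ with $\|\nabla S_r\|_\infty\leq Cr^{1-\kappa}$ for $r\geq1$. If $r|k\cdot\omega|\leq\frac12$, the $k$-th Fourier coefficient of $S_r$ has modulus at least $2r|\Phi_k|/\pi$. So $|\Phi_k|\leq Cr^{-\kappa}$ for all such $r\geq1$ and $k\neq0$. This gives \eqref{coef} when $|k\cdot\omega|\leq\frac12$. For the other $k$ it follows from the boundedness of $\Phi$.
\end{proof}

\begin{lemma}
If \eqref{coef} holds, the flow is uniformly rigid.
\end{lemma}

\begin{proof}
Put $\delta_k=|k\cdot\omega|$. We first show that there are arbitrarily large $R$ for which no $k\in\Z^n$ satisfies
\begin{equation}\label{gap}
|k|\leq(\log R)^2,\qquad R^{-4/\kappa}<\delta_k<R^{-1/(2n)}.
\end{equation}
Suppose not. Put $a=2n(1+4/\kappa)$, take $R$ large, and for $0\leq i\leq n$ let $k_i$ satisfy \eqref{gap} with $R^{a^i}$ in place of $R$. Then $0<\delta_{k_{i+1}}<\delta_{k_i}/R$. By Cramer's rule these $n+1$ vectors satisfy a nontrivial integer relation with coefficients $O((\log R)^{2n})$. Let $i$ be the first index with a nonzero coefficient. Taking the scalar product with $\omega$ gives $\delta_{k_i}\leq C(\log R)^{2n}\delta_{k_i}/R$, which is absurd.

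Take a large $R$ for which \eqref{gap} has no solution. By Dirichlet's theorem there is an integer $1\leq r\leq R$ with $\dist(r\omega,\Z^n)\leq CR^{-1/n}$. Then
$$\|S_r-r\Phi_0\|_\infty\leq C\sum_{k\neq0}|\Phi_k|\min\big(R,\ |k|R^{-1/n}/\delta_k\big).$$
Analyticity and \eqref{coef} give $|\Phi_k|\leq C\min(1,\delta_k^{\kappa/2})e^{-\rho|k|}$ for some $\rho>0$. The terms with $|k|>(\log R)^2$ or $\delta_k\leq R^{-4/\kappa}$ thus add up to $O(1/R)$. The others have $\delta_k\geq R^{-1/(2n)}$ and add up to $O(R^{-1/(2n)})$. Hence $T^{r\Phi_0}\to{\rm Id}$ uniformly along our sequence of $R$. If the integers $r$ are unbounded we are done. Otherwise $T^t={\rm Id}$ for some $t>0$, and we use the multiples of $t$.
\end{proof}

\subsection{Sets that cannot carry the spectrum}

Let $\cK_j$ be the set of pairs $p=(\omega,\Phi)$, in dimensions $n\leq j$, with the following properties:
\begin{itemize}
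\item $|\omega|\leq j$, and $\Phi\geq1/j$ on $\T^n$;
\item $\Phi$ is holomorphic and bounded by $j$ on $|{\rm Im}\,z|<1/j$;
\item $\sup_z\dist(T_p^tz,z)\geq1/j$ for all $t\geq j$.
\end{itemize}
By Montel's theorem, $\cK_j$ is compact in the $C^1$ topology. The union of these sets is the class of flows in Theorem \ref{obstruction}. The measure
$$\sigma^p=\sum_{k\in\Z^n}2^{-|k|}\sigma^p_{e(k\cdot z)}$$
represents the maximal spectral type away from $0$, and it is weakly continuous in $p$ by (C1).

By part (a), for $p\in\cK_j$ it has no atom outside $0$. For $\lambda\neq0$, the upper semicontinuous functions $p\mapsto\sigma^p([\lambda-\delta,\lambda+\delta])$ thus decrease to zero with $\delta$. By Dini's theorem they do so uniformly on $\cK_j$. Surrounding the nonzero rationals by short intervals, we obtain open dense sets $O_{j,i}\subset\R\setminus\{0\}$ with
$$\sigma^p(O_{j,i})<1/i\qquad\text{for all }p\in\cK_j .$$
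The intersection of all the $O_{j,i}$ is the required dense $G_\delta$ set.

For $p\in\cK_j$ the speed of the flow is positive and at most $j^2$. So an orbit segment of duration $\ell=1/(2j^2)$ is embedded, and it is the core of a flow box with time coordinate $t\in[0,\ell]$. Given $\lambda\in\R$, let $f=e(\lambda t)\sin(\pi t/\ell)$ in the box and $f=0$ elsewhere. Then $\|(A_p-\lambda)f\|_p=j^2\|f\|_p$. Hence the spectrum of $A_p$ meets every closed interval of length $2j^2$. In particular $\sigma^p(I_j)>0$, where $I_j=(j^3,(j+1)^3)$.

By lower semicontinuity and compactness there is an integer $i_j$ with $\sigma^p(I_j)>1/i_j$ for all $p\in\cK_j$. Put
$$E_+=\bigcup_{j\geq1}(I_j\cap O_{j,i_j}),\qquad E=E_+\cup(-E_+)\cup(-1,1).$$
The set $E$ is symmetric, open and dense. The intervals $I_j$ are disjoint, so $\sigma^p(I_j\setminus E)>0$ for every $p\in\cK_j$. This proves part (b). \hfill$\Box$

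\end{document}
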